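\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\LL}{\mathscr L}
\newcommand{\XX}{\mathfrak X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ep}{\varepsilon}
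\newcommand{\sums}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

\title[]{Non-vanishing of twists of $\GL_4$ $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_4$ over any number field $F$. We prove that $L(\frac12,\pi\otimes\chi)\neq0$ for at least $Q^2/(\log Q)^{1+\ep}$ normalized Hecke characters $\chi$ of conductor norm at most $Q$ whose archimedean components are as close to trivial as we please. When $F$ is imaginary quadratic these characters have finite order. We also show that the twisted central values determine $\pi$. Non-vanishing was previously known for $F=\Q$, by a theorem of Radziwi\l\l\ and Yang, whose count we also improve. The main new ingredient is a chain of three small primes in the modulus, which lets us use Deligne's bound without a logarithmic loss and hence average over a smooth family of moduli.
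\end{abstract}

\maketitle

\section{Introduction}

It is an old problem to decide whether the central value of an automorphic $L$-function on $\GL_n$ can be made nonzero by a character twist. For $n=2$ this was done by Shimura \cite{Sh} for holomorphic forms and by Rohrlich \cite{Ro} over every number field. Barthel and Ramakrishnan \cite{BR} treated all $n$ and all number fields, at points near the edge of the critical strip. Over $\Q$, Luo \cite{Lu} enlarged their region to $\Re s>1-2/n$, which contains the centre when $n=3$ and just misses it when $n=4$. For quadratic twists on $\GL_3$ over number fields, see Kuan and Lesesvre \cite{KL}.

The case $n=4$ over $\Q$ was settled by Radziwi\l\l\ and Yang \cite{RY}. For $\pi$ cuspidal they proved that
\begin{equation}\label{eq:RY}
\#\{\chi \text{ primitive of conductor}\le Q:\ L(\tfrac12,\pi\otimes\chi)\ne0\}\gg\frac{Q^2}{(\log Q)^4}.
\end{equation}
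This has applications to $p$-adic $L$-functions and to the Bloch--Kato conjecture for $\mathrm{GSp}_4$. Li, Li and Lin \cite{LLL} recently treated a product of $\GL_3$ and $\GL_1$ $L$-functions, again over $\Q$.

\subsection{From the rationals to number fields}

The estimate \eqref{eq:RY} lies exactly at the limit of the large sieve, and its proof wins by only a small power of $\log Q$. The following question is left for future work in \cite{RY}.

\begin{quote}
\emph{Does every cuspidal representation of $\GL_4$ over a number field have a character twist with nonzero central value?}
\end{quote}

We first specify the characters. Twisting by $|\cdot|^{it}$ merely moves the point of evaluation, so such twists must be excluded. Let $F$ be a number field, put $F_\infty=F\otimes\R$ and $d_v=[F_v:\R]$, and let
\[
\HH=\Big\{t=(t_v)_{v\mid\infty}:\ t_v\in\R,\ \sum_vd_vt_v=0\Big\},\qquad
\eta_t(x)=\prod_{v\mid\infty}|x_v|^{id_vt_v}.
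\]
We write $\XX$ for the set of Hecke characters $\chi$ of $F$ whose archimedean component is $\eta_t$ for some $t=t(\chi)\in\HH$. This is a discrete family, and $\chi\in\XX$ has finite order exactly when $t(\chi)=0$. Cuspidal representations are always unitary, and $L(s,\pi)$ denotes the product over the finite places.

\begin{theorem}\label{thm:main}
Let $F$ be a number field and $\pi$ a cuspidal automorphic representation of $\GL_n$ over $F$, with $2\le n\le4$. Let $\ff$ be a nonzero integral ideal and $\ep>0$. For all large $Q$, at least
\[
\frac{Q^2}{(\log Q)^{1+\ep}}
\]
characters $\chi\in\XX$ with $\|t(\chi)\|\le\ep$, whose conductor is prime to $\ff$ and has norm at most $Q$, satisfy $L(\frac12,\pi\otimes\chi)\neq0$.
\end{theorem}

For $F=\Q$ this sharpens \eqref{eq:RY}. Our second result shows that the same values characterize $\pi$.

\begin{theorem}\label{thm:main2}
Let $\pi,\pi'$ be cuspidal automorphic representations of $\GL_n$ over $F$, with $2\le n\le4$. Suppose that for some constant $c$, some $\ff$ and some $\ep>0$ we have
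\[
L(\tfrac12,\pi\otimes\chi)=c\,L(\tfrac12,\pi'\otimes\chi)
\]
for all $\chi\in\XX$ with conductor prime to $\ff$ and $\|t(\chi)\|\le\ep$. Then $c=1$ and $\pi\simeq\pi'$.
\end{theorem}

Results of this kind go back to Luo and Ramakrishnan \cite{LR}. See \cite{MS,KL} for $\GL_3$ and \cite{WWYY} for Siegel eigenforms.

If $F$ is imaginary quadratic then $\HH=\{0\}$. Applying Theorem \ref{thm:main} to a twist of $\pi$, we obtain the following.

\begin{corollary}\label{cor}
Let $\pi$ be a cuspidal automorphic representation of $\GL_4$ over an imaginary quadratic field, and let $\chi_0$ be a unitary Hecke character. There are infinitely many Hecke characters $\chi$ of finite order, with conductor prime to any given ideal, such that $L(\frac12,\pi\otimes\chi_0\chi)\ne0$.
\end{corollary}

When $F$ has infinitely many units, the characters in Theorem \ref{thm:main} may have infinite order, and we do not prove the finite order statement for such $F$. The known moduli with large ray class groups \cite{Ro} are very sparse, while our argument, like that of \cite{RY}, has only a power of $\log Q$ to spare.

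\subsection{Remarks about the proofs}

Both theorems come from a first moment, stated in Proposition \ref{prop:moment}. We handle the units by letting the archimedean parameter vary, following Blomer and Brumley \cite{BB}. The overall plan is that of Radziwi\l\l\ and Yang. One uses a slightly unbalanced approximate functional equation. The shorter sum is estimated by Luo's method \cite{Lu}, with moduli that have small prime factors. The longer sum is split into a sifted part and a bilinear part, as in the work of Green \cite{Gr} and Fouvry and Radziwi\l\l\ \cite{FR}.

The difference lies in the moduli. Deligne's bound loses a constant at every prime factor of the modulus, and for this reason \cite{RY} uses moduli with unusually few prime factors. Their bilinear estimate then needs the bounds of Duke, Friedlander and Iwaniec \cite{DFI} for Kloosterman fractions, as well as a Siegel--Walfisz theorem for $\pi$. We apply Deligne's bound at only two primes of the modulus and use Parseval's identity for the rest (Proposition \ref{prop:dual}). The modulus can then run over all lattice points in a region, subject to conditions at three small primes. As a result the bilinear estimate (Proposition \ref{prop:corr}) becomes a determinant equation of the type solved by Estermann \cite{Es}. It needs only Weil's bound, and so it works over any number field.

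\section{Preliminaries}

\subsection{Notation}

Let $d=[F:\Q]$, let $\OO$ be the ring of integers and $\fd$ the different. For $x\in F_\infty$ put $\|x\|=\max_v|x_v|$, $Nx=\prod_v|x_v|^{d_v}$ and $e(x)=\exp(2\pi i\operatorname{Tr}x)$. We write $\tau$ for the divisor function on ideals. A star on a sum restricts it to primitive characters or to reduced residues.

Fix integral ideals $\fc$ representing the ideal classes, and a nonzero integral ideal $\fa$. Let $\fn$ be the conductor of $\pi$ and $\fn_0=\fn\fd^n$. Let $f$ be a positive integer divisible by the product of $6\ff\fa\fn_0$ with all the $\fc$. Implied constants may depend on these data and on the fixed test functions below. The parameter $Q$ is large, and $\LL=\log Q$.

For $z\in F_\infty^\times$, a \emph{box} $\BB(z)$ is the set of $x$ with $|x_v|\asymp|z_v|$ for all $v$. Its \emph{skewness} is
\[
\sigma(z)=\max_v\big|\log(|z_v|/Nz^{1/d})\big|,
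\]
and $z$ is \emph{balanced} if $\sigma(z)\ll1$. By Dirichlet's unit theorem, every $z$ is a unit times a balanced element. Also, each ideal has $O(1)$ generators in a box. Nonzero elements of a fractional ideal $\fb$ have norm at least $N\fb$, so a packing argument gives
\begin{equation}\label{eq:count}
\#\big((\xi_0+\fb)\cap\BB(z)\big)\ll1+Nz/N\fb,
\end{equation}
and the $1$ may be dropped if $\xi_0=0$. We use a smooth partition of unity on $F_\infty^\times$ into boxes $\BB(z)$ with all $z_v\in2^{\mathbb Z}$. For each value of $Nz$ we have $\sum_z(1+\sigma(z))^{-d-1}\ll1$.

\subsection{Rankin--Selberg estimates}

Write
\[
L(s,\pi)=\sum_\fm\frac{\lambda(\fm)}{N\fm^s}=\prod_\fp\prod_{i\le n}\Big(1-\frac{\alpha_i(\fp)}{N\fp^s}\Big)^{-1},\qquad
D(s)=\sum_\fm\frac{b(\fm)}{N\fm^s}=\prod_\fp\prod_{i,j}\Big(1-\frac{\alpha_i(\fp)\overline{\alpha_j(\fp)}}{N\fp^s}\Big)^{-1}.
\]
Cauchy's identity gives $|\lambda(\fm)|^2\le b(\fm)$, and $\log D(s)$ has nonnegative coefficients. By \cite{JS,LRS} there is $\delta>0$ with $|\alpha_i(\fp)|^2\le N\fp^{1-2\delta}$ for all $\fp$. The function $D(s)$ agrees with $L(s,\pi\times\widetilde\pi)$ up to finitely many Euler factors. Hence it continues to $\Re s\ge1-\delta$ with polynomial growth, and its only pole there is a simple one at $s=1$ (see \cite{Co}). In particular
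\begin{equation}\label{eq:RS}
\sum_{N\fm\le Z}b(\fm)\ll Z.
\end{equation}

Let $B$ be a constant, to be chosen in Section \ref{sec:direct}, and put
\[
y_0=\LL^B,\qquad y_1=\exp(\LL^{1/2}),\qquad y_2=\exp(\LL^{2/3}),\qquad \cS=\{\fp:y_0<N\fp\le y_1\}.
\]
We write $\fl\mid\cS^\infty$ if all prime factors of $\fl$ lie in $\cS$.

\begin{lemma}\label{lem:sieve}
For $Z\geq Q$ we have
\[
\sum_{\substack{N\fm\le Z\\(\fm,\cS)=1}}b(\fm)\ll Z\,\frac{\log\LL}{\LL^{1/2}},\qquad\qquad
\sum_{\substack{\fl\mid\cS^\infty\\N\fl>y_2}}\frac{b(\fl)}{N\fl}\ll\LL^{-10}.
\]
\end{lemma}

\begin{proof}
Write $\log D(s)=\sum c(\fp^k)N\fp^{-ks}$. As $\kappa\downarrow0$ we have $\log D(1+\kappa)=\log(1/\kappa)+O(1)$ and $-D'/D(1+\kappa)\ll1/\kappa$. Taking $\kappa=1/\log y$ and using $c(\fp^k)\ge0$, we get
\[
\sum_{N\fp^k\le y}\frac{c(\fp^k)}{N\fp^k}=\log\log y+O(1).
\]
The terms of $\log D(s)$ with $k>2/\delta$ contribute $O(1)$ throughout $\Re s\ge1-\delta$. Let $D_\cS$ be the Euler product over $\cS$, and now put $\kappa=1/\log y_1$. It follows that
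\[
D_\cS(1)\gg\frac{\log y_1}{\log y_0},\qquad D_\cS(1-\kappa)\le\LL^{O(1)}.
\]

The second sum in the lemma is at most $y_2^{-\kappa}D_\cS(1-\kappa)$, which is acceptable. For the first, insert a smooth majorant and apply Mellin inversion to $D(s)/D_\cS(s)$. Move the contour to $\Re s=1-\kappa$, where $|D_\cS(s)^{-1}|\le D_\cS(1-\kappa)$. The result is $O(Z/D_\cS(1)+Z^{1-\kappa}\LL^{O(1)})$.
\end{proof}

\subsection{Hecke characters and the large sieve}

Let $W\ge0$ be a nonzero smooth function supported in a small neighbourhood of $\frac12\in F_\infty$, and let
\[
\QQ=\{q\in\OO:\ q\equiv1\ (\mathrm{mod}\ f),\ W(q/Q^{1/d})\neq0\}.
\]
Every $q\in\QQ$ is balanced, with $Q\ll Nq\le Q$. We take the neighbourhood so small that distinct elements of $\QQ$ generate distinct ideals.

Let $\XX(q)$ be the set of $\chi\in\XX$ of conductor $q\OO$. Each such $\chi$ lies over a primitive character $\psi$ of $(\OO/q)^\times$, in the sense that
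\[
\chi(\xi\OO)=\psi(\xi)\,\eta_{t(\chi)}(\xi)^{-1}\qquad\text{for $\xi$ prime to $q$}.
\]
We regard $\psi$ as a function on all elements of $F$ that are integral at $q$, vanishing on those not prime to $q$.

\begin{lemma}\label{lem:orth}
There is a Haar measure on $\HH$ with the following property. For $\Phi\in C_c^\infty(\HH)$, any primitive $\psi$ modulo $q$ and any fractional ideal $\fb$ prime to $q$,
\[
\sum_{\chi\text{ over }\psi}\Phi(t(\chi))\chi(\fb)=\sum_{\xi\OO=\fb}\psi(\xi)\check\Phi(\xi),\qquad\text{where }\ \check\Phi(x)=\int_\HH\Phi(t)\eta_t(x)^{-1}\,dt .
\]
Moreover, $O(1)$ characters over $\psi$ have $\|t(\chi)\|\ll 1$.
\end{lemma}

\begin{proof}
A pair $(\psi,t)$ comes from some $\chi$ if and only if $\psi=\eta_t$ on $\OO^\times$. In that case $\chi$ is unique up to a character of the class group. So both sides vanish unless $\fb$ is principal and $\psi$ is trivial on the roots of unity. In the remaining case the admissible $t$ form a coset of the lattice dual to the unit lattice. This gives the last claim, and the identity is Poisson summation over that coset.
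\end{proof}

Since $q$ is prime to $\fd$, the character $x\mapsto e(x/q)$ is primitive modulo $q$. For primitive $\psi$ the Gauss sum $g(\psi)=Nq^{-1/2}\sum_{a\bmod q}\psi(a)e(a/q)$ has modulus one, and
\begin{equation}\label{eq:gauss}
\overline\psi(x)=\frac{1}{g(\psi)\sqrt{Nq}}\sums_{a\bmod q}\psi(a)e(ax/q)\qquad(x\in\fd^{-1}).
\end{equation}
We need the large sieve (compare \cite{Hu}) in a form that counts neighbours.

\begin{lemma}\label{lem:LS}
Let $Z\ge1$.

\textup{(i)} Let $\alpha$ run over finitely many points of $F_\infty$ that are distinct modulo $\OO$. Let $\nu(\alpha)$ be the number of points $\alpha'+k$, with $k\in\OO$, at distance at most $Z^{-1/d}$ from $\alpha$. Then
\[
\sum_{\substack{x\in\fd^{-1}\\\|x\|\ll Z^{1/d}}}\Big|\sum_\alpha c_\alpha e(\alpha x)\Big|^2\ll Z\sum_\alpha|c_\alpha|^2\nu(\alpha).
\]

\textup{(ii)} Uniformly for $u\in\OO^\times$,
\[
\sum_{\substack{\xi\in f^{-1}\OO\\\|\xi/u\|\ll Z^{1/d}}}\Big|\sum_{q\in\QQ}\ \sums_{\psi\bmod q}c_\psi\psi(\xi)\Big|^2\ll(Q^2+Z)\sum_\psi|c_\psi|^2.
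\]
In particular this holds for the sum over $\xi\in f^{-1}\OO\cap\BB(z)$, with $Z=1+Nz$.
\end{lemma}

\begin{proof}
For (i), insert a nonnegative majorant whose Fourier transform is supported in $\|y\|\le Z^{-1/d}$. Then apply Poisson summation and use $2|c_\alpha c_{\alpha'}|\le|c_\alpha|^2+|c_{\alpha'}|^2$.

For (ii), write $\xi=ux/f$ and expand $\psi(x)$ by \eqref{eq:gauss}. The resulting coefficients have square sum at most $\sum|c_\psi|^2$. Distinct reduced fractions $a/q$ are $\gg Q^{-2/d}$ apart, because a nonzero $h\in\OO$ has $\|h\|\ge1$. Thus $\nu\ll1+Q^2/Z$, and (i) applies.
\end{proof}

\subsection{The first moment}

Put
\[
P_1=\LL^{1/8},\qquad P_2=\LL^4,\qquad P_3=\LL^5.
\]
Let $\PP_i$ consist of one balanced generator of each principal prime ideal with norm in $[P_i,2P_i]$. For $q\in\QQ$ define
\[
w(q)=W(q/Q^{1/d})\prod_{i=1}^3\#\{p\in\PP_i:\ p\mid q,\ p^2\nmid q\}.
\]
The prime ideal theorem for the principal class gives $\sum_{p\in\PP_i}1/Np\asymp1/\log\LL$. Counting lattice points, we find that for each fixed $j\geq1$
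\begin{equation}\label{eq:w}
w(q)\ll\LL^3,\qquad\sum_qw(q)^j\ll Q,\qquad\sum_qw(q)\gg\frac{Q}{(\log\LL)^3}.
\end{equation}
Since $q$ is prime to $6$, the number $\phi^*(q)$ of primitive characters modulo $q$ is at least $Nq\prod_{\fp\mid q}(1-2/N\fp)\gg Q(\log\LL)^{-2d}$. Therefore
\begin{equation}\label{eq:M}
\mathcal M:=\sum_qw(q)\phi^*(q)\gg Q^2(\log\LL)^{-2d-3}.
\end{equation}
Fix a nonzero $\Phi\in C_c^\infty(\HH)$ with $\Phi\geq0$, supported in $\|t\|\le\ep$, so that $\check\Phi(1)>0$.

\begin{proposition}[The twisted first moment]\label{prop:moment}
For $2\le n\le4$,
\[
I:=\sum_{q\in\QQ}w(q)\sum_{\chi\in\XX(q)}\Phi(t(\chi))\,\overline\chi(\fa)L(\tfrac12,\pi\otimes\chi)
=\frac{\lambda(\fa)}{\sqrt{N\fa}}\,\check\Phi(1)\,\mathcal M+O\big(Q^2\LL^{-1/17}\big).
\]
\end{proposition}

Theorem \ref{thm:main2} follows at once. Choose $f$ to suit both $\pi$ and $\pi'$, and let $Q\to\infty$. By \eqref{eq:M} we obtain $\lambda_\pi(\fa)=c\lambda_{\pi'}(\fa)$ for every $\fa$. Taking $\fa=\OO$ gives $c=1$, and strong multiplicity one \cite{JS} gives $\pi\simeq\pi'$. The case $\fa=\OO$ also gives infinitely many nonzero twists, which we count in Section \ref{sec:count}.

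To prove the proposition we use the functional equation. For $\chi\in\XX(q)$ over $\psi$, with $t=t(\chi)$, the function $L(s,\pi\otimes\chi)$ is entire and
\[
L(\tfrac12+s,\pi\otimes\chi)=\epsilon(\chi)\,\gamma(s,t)\,(N\fn_0Nq^n)^{-s}L(\tfrac12-s,\widetilde\pi\otimes\overline\chi),
\]
where $\gamma(s,t)$ is the product of the archimedean gamma factors. At a prime $\fp^k\,\|\,q$ the local root number is $\omega_\pi(\fp)^k\epsilon(\frac12,\chi_\fp)^n$, with $\omega_\pi$ the central character. Since $\prod_{\fp\mid q}\chi_\fp(q)=\eta_t(q)^{-1}$, we get
\[
\epsilon(\chi)=\epsilon_0\,\omega_\pi(q\OO)\,\chi(\fn_0)\,\eta_t(q)^{-n}g(\psi)^n,
\]
where $\epsilon_0$ has modulus one and depends only on $\pi$.

Let $V$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with Mellin transform $\widetilde V$. For any $X>0$, a contour shift gives
\begin{equation}\label{eq:afe}
L(\tfrac12,\pi\otimes\chi)=\sum_\fm\frac{\lambda(\fm)\chi(\fm)}{\sqrt{N\fm}}V\Big(\frac{N\fm}X\Big)
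+\epsilon(\chi)\sum_\fm\frac{\overline{\lambda(\fm)\chi(\fm)}}{\sqrt{N\fm}}V_t^*\Big(\frac{XN\fm}{N\fn_0Nq^n}\Big),
\end{equation}
where
\begin{equation}\label{eq:Vstar}
V_t^*(y)=-\frac1{2\pi i}\int_{(2)}\widetilde V(-s)\gamma(-s,t)y^{-s}\,ds.
\end{equation}
By \cite{JS}, $\gamma(-s,t)$ is holomorphic in a half-plane $\Re s>-\delta'$ with $\delta'>0$, and it has polynomial growth in vertical strips. Hence, for bounded $t$, the function $V_t^*(y)$ and its derivatives in $t$ and $\log y$ are $O((1+y)^{-A})$ for every $A$.

Take $X=Q^2P_1^3$, and write $I=I_1+I_2$ according to \eqref{eq:afe}. Define
\[
\kappa_q(\xi)=\sums_{\psi\bmod q}\psi(\xi),\qquad\kappa_q^*(\xi)=\sums_{\psi\bmod q}g(\psi)^n\overline\psi(\xi),\qquad K(\xi)=\sum_qw(q)\kappa_q(\xi).
\]
Lemma \ref{lem:orth} gives
\begin{align}
I_1&=\sum_{0\neq\xi\in\fa^{-1}}\frac{\lambda(\xi\fa)}{\sqrt{N(\xi\fa)}}V\Big(\frac{N(\xi\fa)}X\Big)\check\Phi(\xi)K(\xi),\label{eq:I1}\\
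I_2&=\epsilon_0\sum_{0\ne\xi\in\fa\fn_0^{-1}}\frac{\overline{\lambda(\xi\fn_0\fa^{-1})}}{\sqrt{N(\xi\fn_0\fa^{-1})}}\sum_qw(q)\,\omega_\pi(q\OO)\,\Psi(\xi/q^n)\,\kappa_q^*(\xi),\label{eq:I2}
\end{align}
where $\Psi(x)=\int_\HH\Phi(t)\eta_t(x)V_t^*(XNx/N\fa)\,dt$. Integration by parts in $t$ shows that $\check\Phi(x)$ and $\Psi(x)$, with their derivatives in the variables $\log|x_v|$, decay faster than any power of $\sigma(x)$. We treat $I_1$ in Section \ref{sec:direct} and $I_2$ in Section \ref{sec:dual}.

\section{The direct sum}\label{sec:direct}

The term $\xi=1$ of \eqref{eq:I1} is the main term of Proposition \ref{prop:moment}. We show that the other terms contribute $O(Q^2\LL^{-1/17})$.

By the partition of unity, $I_1$ is a sum of the quantities $(1+\sigma(z))^{-d-11}S(z)$ over boxes with $1\ll Nz\ll X$. Here
\[
S(z)=Nz^{-1/2}\sum_{\xi\in\fa^{-1}}\lambda(\xi\fa)\Omega_z(\xi)K(\xi),
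\]
the function $\Omega_z$ is supported in $\BB(z)$, and the derivatives of $x\mapsto\Omega_z(zx)$ are bounded uniformly in $z$. By Lemma \ref{lem:LS}(ii) and \eqref{eq:w},
\begin{equation}\label{eq:KLS}
\sum_{\xi\in f^{-1}\OO\cap\BB(z)}|K(\xi)|^2\ll XQ^2=Q^4\LL^{3/8}.
\end{equation}
Cauchy--Schwarz and \eqref{eq:RS} give $S(z)\ll Q^2\LL^{3/16}$, so the boxes with $\sigma(z)>\LL^{1/2}$ contribute $O(Q^2/\LL)$. From now on $\sigma(z)\le\LL^{1/2}$.

\subsection*{Step 1: The short boxes}

For $\xi\ne1$ we have $|\kappa_q(\xi)|\le\sum_{\fe\mid(q,\,\xi-1)}N\fe$. By \eqref{eq:count} and \eqref{eq:w},
\begin{equation}\label{eq:Kdiv}
K(\xi)\ll Q\LL^3\,\tau(\fm_\xi),
\end{equation}
where $\fm_\xi$ is the part of $(\xi-1)\OO$ prime to $f$.

\begin{lemma}\label{lem:div}
There is a constant $C=C(F)$ with the following property. Let $\fb\subset f^{-2}\OO$ be a fractional ideal with $N\fb\le Q^{1/2}$. If $Q\le Nz\le Q^3$ and $\sigma(z)\le\LL^{1/2}$, then
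\[
\sum_{\xi\in\fb\cap\BB(z)}|K(\xi)|^2\ll Q^2\LL^C\,\frac{Nz}{N\fb}.
\]
\end{lemma}

\begin{proof}
We use Landreau's device \cite{La}. Since $N\fm_\xi\le Q^4$, the ideal $\fm_\xi$ is a product of at most $16$ primes and at most $17$ ideals of norm at most $Q^{1/2}$. Hence
\[
\tau(\fm_\xi)^2\ll\sum_{\fe\mid\fm_\xi,\ N\fe\le Q^{1/2}}\tau(\fe)^{34}.
\]
The conditions $\xi\in\fb$ and $\fe\mid\fm_\xi$ confine $\xi$ to at most one coset of $\fb\fe$. Now apply \eqref{eq:Kdiv} and \eqref{eq:count}, and sum over $\fe$.
\end{proof}

We fix $B=C+10$. For $Nz<Q$, the bound \eqref{eq:Kdiv} shows that the terms $\xi\neq1$ contribute $O(Q^{3/2+o(1)})$. For $Q\le Nz\le Q^2\LL^{-B}$, Lemma \ref{lem:div} gives $S(z)\ll Q\LL^{C/2}Nz^{1/2}$, and these boxes contribute $O(Q^2/\LL)$.

\subsection*{Step 2: The sifted part of the long boxes}

We are left with the boxes satisfying
\begin{equation}\label{eq:long}
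Q^2\LL^{-B}<Nz\ll Q^2\LL^{3/8},\qquad\sigma(z)\le\LL^{1/2}.
\end{equation}
There are $O(\log\LL)$ values of $Nz$ in this range, so it suffices to prove that
\begin{equation}\label{eq:goal}
S(z)\ll Q^2\LL^{-1/16}\log\LL.
\end{equation}

Factor $\xi\fa=\fl\fm$ with $\fl\mid\cS^\infty$ and $(\fm,\cS)=1$. By Cauchy--Schwarz, \eqref{eq:KLS} and the first bound of Lemma \ref{lem:sieve}, the terms with $\fl=\OO$ contribute
\[
\ll\big(\LL^{-1/2}\log\LL\cdot Q^4\LL^{3/8}\big)^{1/2},
\]
which is consistent with \eqref{eq:goal}. In the same way, \eqref{eq:RS} and the second bound of the lemma show that the terms with $N\fl>y_2$ contribute $O(Q^2/\LL)$.

\subsection*{Step 3: The bilinear part}

The remaining terms have $y_0<N\fl\le y_2$. Here we need the following estimate, which is proved in Section \ref{sec:corr}.

\begin{proposition}\label{prop:corr}
There is $\delta_1>0$ such that, for $z$ satisfying \eqref{eq:long} and distinct balanced $\ell,\ell'\in f^{-1}\OO$ of norm $O(y_2)$,
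\[
\Sigma:=\sum_{x\in\fd^{-1}}\Omega_z(\ell x)\overline{\Omega_z(\ell'x)}K(\ell x)\overline{K(\ell'x)}\ll Q^{4-\delta_1}.
\]
\end{proposition}

Restrict $\fl$ to one ideal class and to a dyadic range $N\fl\asymp L$. We may then write $\fl=\ell\fc\fa$, with $\fc$ a fixed class representative and $\ell\in f^{-1}\OO$ balanced. Put $\xi=\ell x$, so that $x\OO=\fc\fm$. These terms of $S(z)$ equal
\[
Nz^{-1/2}\sum_{x\in\OO}\beta(x)\sum_\ell\lambda(\fl)\Omega_z(\ell x)K(\ell x),
\]
where $\beta(x)=\lambda(x\fc^{-1})$ if $x\fc^{-1}$ is integral and prime to $\cS$, and $\beta(x)=0$ otherwise. The variable $x$ lies in a box of norm $\asymp Nz/L$, on which $\sum|\beta(x)|^2\ll Nz/L$.

Apply Cauchy--Schwarz in $x$, extend the sum to $\fd^{-1}$ and open the square. For $\ell=\ell'$ use Lemma \ref{lem:div} with $\fb=\ell\fd^{-1}$, and for $\ell\ne\ell'$ use Proposition \ref{prop:corr}. By \eqref{eq:RS}, the squared modulus of our sum is
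\[
\ll\frac1L\Big(L\cdot Q^2\LL^C\frac{Nz}L+L^2Q^{4-\delta_1}\Big)\ll\frac{Q^4\LL^{C+1}}L+LQ^{4-\delta_1}.
\]
Since $\LL^{C+10}\ll L\le Q^{o(1)}$, summing over the classes and over dyadic $L$ gives $O(Q^2/\LL)$. This proves \eqref{eq:goal}.

\section{The dual sum}\label{sec:dual}

We now show that $I_2\ll Q^2\LL^{-1/17}$. First we record some properties of $\kappa_q^*$, valid for any modulus $q$ prime to $f$. By \eqref{eq:gauss},
\[
\kappa_q^*(x)=\sums_{a\bmod q}\widehat\kappa_q^*(a)e(ax/q),\qquad\widehat\kappa_q^*(a)=\frac1{\sqrt{Nq}}\sums_{\psi\bmod q}g(\psi)^{n-1}\psi(a),
\]
and orthogonality gives
\begin{equation}\label{eq:parseval}
\sum_{a\bmod q}|\widehat\kappa^*_q(a)|^2\le Nq.
\end{equation}
If $\psi_1,\psi_2$ have coprime moduli $p,r$, then $g(\psi_1\psi_2)=\psi_1(r)\psi_2(p)g(\psi_1)g(\psi_2)$. Hence
\begin{equation}\label{eq:twmult}
\kappa^*_{pr}(x)=\kappa_p^*(x\overline r^n)\,\kappa_r^*(x\overline p^n),\qquad
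\widehat\kappa^*_{pr}(a)=\widehat\kappa^*_p(ar^{n-1})\,\widehat\kappa^*_r(ap^{n-1}).
\end{equation}
Finally, for a prime $p$, $j\geq1$ and $p\nmid x$, Deligne's bound \cite{De} states that
\[
\Big|\sum_{x_1\cdots x_j\equiv x\ (p)}e\Big(\frac{x_1+\dots+x_j}p\Big)\Big|\le j\,Np^{(j-1)/2}.
\]
Opening the Gauss sums, we deduce that
\begin{equation}\label{eq:deligne}
|\kappa_p^*(x)|\le(n+1)\sqrt{Np},\qquad|\widehat\kappa_p^*(a)|\le n.
\end{equation}

\subsection*{Key step: A mean square bound with no logarithmic loss}

\begin{proposition}\label{prop:dual}
Let $P=P_i$ with $i\in\{1,2\}$. Uniformly in $z$ and in complex numbers $|c_q|\le1$,
\[
\sum_{\xi\in f^{-1}\OO\cap\BB(z)}\Big|\sum_{q\in\QQ}c_qw(q)\kappa_q^*(\xi)\Big|^2\ll P^2Q^2Nz+\frac{Q^4}P.
\]
\end{proposition}

\begin{proof}
Put $P'=P_{i+1}$, $R=Q/P$ and $Z=Nz+Q^2/P^3$. Write $\xi=ux/f$ with a fixed unit $u$, so that $x\in\OO$ and $\|x\|\ll Z^{1/d}$.

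To each $q$ with $w(q)\ne0$ assign one $p\in\PP_i$ dividing it exactly once, and write $q=pr$. Group the moduli according to $p$ and the class $b$ of $r$ modulo $p$. There are $O(P^2)$ groups. Within a group, the factor $\kappa_p^*(\xi\overline r^n)$ in \eqref{eq:twmult} does not depend on $r$, and it is $O(P^{1/2})$ by \eqref{eq:deligne}. By Cauchy--Schwarz and Lemma \ref{lem:LS}(i), the sum to be bounded is
\begin{equation}\label{eq:groups}
\ll P^3Z\sum_{p,b}\ \sum_{r}w(pr)^2\sums_{a\bmod r}\rho_r(a)\,\nu(a/r).
\end{equation}
Here $\rho_r(a)=|\widehat\kappa_r^*(af\overline up^n)|^2$, and $\nu(a/r)$ counts the reduced fractions $a'/r'$ within $Z^{-1/d}$ of $a/r$ for which $pr'$ lies in the same group as $pr$. We claim that
\begin{equation}\label{eq:claim}
\sums_{a\bmod r}\rho_r(a)\,\nu(a/r)\ll R.
\end{equation}
Given this, \eqref{eq:w} shows that \eqref{eq:groups} is $O(P^3ZRQ)=O(P^2Q^2Z)$, as required.

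The fraction $a/r$ itself contributes $O(R)$ to \eqref{eq:claim}, by \eqref{eq:parseval}. For its other neighbours we use the next prime of the chain. Write $r=p's$ with $p'\in\PP_{i+1}$ and $p'\nmid s$. By \eqref{eq:parseval}, \eqref{eq:twmult} and \eqref{eq:deligne},
\[
\rho_r(a)\le n^2\rho'(a),
\]
where $\rho'$ depends only on $a$ modulo $s$ and $\sum_{a\bmod s}\rho'(a)\le Ns\ll R/P'$. It therefore suffices to show that, for a fixed class of $a$ modulo $s$, the sum of $\nu(a/r)-1$ over the classes of $a$ modulo $p'$ is $O(P')$.

A neighbour $a'/r'\neq a/r$ gives a nonzero integer $h=ar'-a'r$ with
\[
\|h\|\ll(R^2/Z)^{1/d}\le P^{1/d}.
\]
There are $O(P)$ such $h$. Given $h$, we have $r'\equiv\overline ah\pmod s$ and $r'\equiv b\pmod p$. By \eqref{eq:count} this leaves
\[
\ll1+\frac R{N(ps)}\ll\frac{P'}P
\]
choices of $r'$. Since $Nh\ll P=o(P')$, the prime $p'$ does not divide $h$. The congruence $ar'\equiv h\pmod{p'}$ therefore determines $a$ modulo $p'$, and then $a'$ is determined as well. The total is $O(P')$, which proves \eqref{eq:claim}.
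\end{proof}

\subsection*{Summing over the boxes}

Put $Y=Q^n/X$. Since $n\le4$, we have $Y\le Q^2/P_1^3$. Let $\xi\in\BB(z)$. On a fixed neighbourhood of the support of $W$, the function $y\mapsto\Psi(\xi Q^{-n/d}y^{-n})$ and its derivatives are $O\big((1+\sigma(z))^{-A}(1+Nz/Y)^{-A}\big)$. Multiplying by a fixed cutoff and applying Fourier inversion, we can write
\[
\Psi(\xi/q^n)=\int_{F_\infty}\Psi_\xi(\zeta)\,e(\zeta q/Q^{1/d})\,d\zeta,\qquad
\Psi_\xi(\zeta)\ll\Big((1+\|\zeta\|)(1+\sigma(z))\Big(1+\frac{Nz}Y\Big)\Big)^{-A}.
\]
Insert this in \eqref{eq:I2}. For each $z$ and $\zeta$, apply Cauchy--Schwarz, \eqref{eq:RS} and Proposition \ref{prop:dual}. With $Z\gg1$ running over powers of two, we obtain
\[
I_2\ll\sum_Z\Big(1+\frac ZY\Big)^{-2}\min_{i=1,2}\Big(P_iQ\sqrt Z+\frac{Q^2}{\sqrt{P_i}}\Big).
\]
For the $O(\LL)$ values $Z\le Q^2/P_2^3$ we take $i=2$, and these contribute $O(Q^2/\LL)$. For larger $Z$ we take $i=1$, and these contribute $O(Q^2P_1^{-1/2}\log\LL)$. Since $P_1^{1/2}=\LL^{1/16}$, Proposition \ref{prop:moment} follows, subject to Proposition \ref{prop:corr}.

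\section{Proof of Proposition \ref{prop:corr}}\label{sec:corr}

Throughout this section $\theta>0$ is a small constant, and the implied constants in the exponents $O(\theta)$ depend only on $d$.

\subsection*{Step 1: Poisson summation}

By \eqref{eq:gauss} we may write $\kappa_q(x)=\sum^*_{a}\widehat\kappa_q(a)e(ax/q)$. Thus
\[
K(\ell x)=\sum_{(q,\ell)=1}w(q)\sums_{a\bmod q}\widehat\kappa_q(a\overline\ell)\,e(ax/q),
\]
where $\overline\ell\in\OO$ is the inverse of $\ell$ modulo $q$. Put $U(x)=\Omega_z(\ell x)\overline{\Omega_z(\ell'x)}$ and $\widehat U(y)=\int U(x)e(xy)\,dx$. The function $U$ is supported on a box with sides $Q^{2/d+o(1)}$ and is smooth at that scale. In particular $\widehat U\ll Q^{2+o(1)}$. Poisson summation gives, up to a constant factor,
\begin{equation}\label{eq:det}
\Sigma=\sum_{h\in\OO}\ \sum_{q,q'}w(q)w(q')\,\widehat U\Big(\frac h{qq'}\Big)\sum_{\substack{a'\bmod q',\ a\in\OO\\aq'-a'q=h}}\widehat\kappa_q(a\overline\ell)\,\overline{\widehat\kappa_{q'}(a'\overline{\ell'})},
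\end{equation}
with the conditions $(a\ell,q)=(a'\ell',q')=1$. The terms with $\|h\|>Q^{\theta^2}$ are negligible.

If $h=0$ then $q=q'$ and $a=a'$. By Parseval's identity the inner sum is then at most $|\kappa_q(\ell/\ell')|$ in modulus. As $\ell\neq\ell'$, this is at most $\sum_{\fe\mid f(\ell-\ell')}N\fe=Q^{o(1)}$. So $h=0$ contributes $O(Q^{3+o(1)})$. If $h\neq0$, the inner sum has at most $Nh$ terms.

\subsection*{Step 2: Reciprocity}

Let $\fp^k\,\|\,q$, and let $e_\fp$ be the $\fp$-component of $e$ on $F$. The factor of $\kappa_q$ at $\fp$ is the sum over all characters modulo $\fp^k$ minus the sum over all characters modulo $\fp^{k-1}$, both restricted to $\fp\nmid x$. For $(a,q)=1$, the factor of $\widehat\kappa_q(a)$ at $\fp$ is therefore
\[
\Big(1-\frac1{N\fp}\Big)e_\fp(-a/q)+\frac{\mathbf 1_{k=1}}{N\fp}=e_\fp(-a/q)\big(1+\gamma_\fp(a,q)\big).
\]
Here $|\gamma_\fp|\le2/N\fp$, and $\gamma_\fp$ depends only on $a$ and $q$ modulo $\fp^2$. Multiplying out, we get
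\[
\widehat\kappa_q(a)=e(-a/q)\sum_{\substack{\fe\mid q\text{ squarefree}\\N\fe\le Q^\theta}}\ \prod_{\fp\mid\fe}\gamma_\fp(a,q)+O(Q^{-\theta+o(1)}).
\]
The error contributes $O(Q^{4-\theta+2d\theta^2+o(1)})$ to \eqref{eq:det}.

Now fix $h\neq0$, the ideals $\fe,\fe'$ in the two expansions, and the six primes counted by $w(q)w(q')$. There are $Q^{O(\theta)}$ choices. Choose a positive integer $M\le Q^{O(\theta)}$ divisible by $f$, $h$, $f\ell$, $f\ell'$, $\fe^2$, $\fe'^2$ and the squares of the six primes. We call a function \emph{periodic} if it is bounded and depends only on $a,a',q,q'$ modulo $M$. The products of the $\gamma_\fp$ are periodic, and so are the divisibility conditions. The coprimality conditions are periodic too, because any common factor of $a,q$ or of $a',q'$ divides $h$.

With $\ell_0=f\ell$, we have $\overline{\ell_0}/q+\overline q/\ell_0\equiv1/(\ell_0q)\pmod\OO$. Hence $e(-a\overline\ell/q)$ equals $e(-a/(\ell q))$ times a periodic function, and the same holds for $a',\ell',q'$. Since $a/q=a'/q'+h/(qq')$,
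\[
e\Big(-\frac{a\overline\ell}q\Big)e\Big(\frac{a'\overline{\ell'}}{q'}\Big)=e\Big(\frac{\mu a'}{Mq'}\Big)e\Big(-\frac h{\ell qq'}\Big)\times(\text{periodic}),\qquad\mu=M\Big(\frac1{\ell'}-\frac1\ell\Big).
\]
Note that $\mu\in\OO$, that $\|\mu\|\le Q^{O(\theta)}$, and that $\mu\ne0$ because $\ell\neq\ell'$.

Let $a'$ run modulo $c=Mq'$, which multiplies the inner sum in \eqref{eq:det} by $M^d$. Fix $q'$, and fix the classes $a_0,a_0',q_0$ of $a,a',q$ modulo $M$. The determinant equation, together with $a\equiv a_0$, becomes
\[
a'q\equiv m\pmod c,\qquad m=a_0q'-h.
\]
Apart from $Q^{O(\theta)}$ choices and the sum over $q'$, it remains to bound
\begin{equation}\label{eq:inner}
\sum_{\substack{q\in\OO\\q\equiv q_0\ (M)}}W_1(q)\sum_{\substack{a'\bmod c,\ a'\equiv a_0'\ (M)\\a'q\equiv m\ (c)}}e\Big(\frac{\mu a'}c\Big),\qquad
W_1(q)=W\Big(\frac q{Q^{1/d}}\Big)\widehat U\Big(\frac h{qq'}\Big)e\Big(-\frac h{\ell qq'}\Big).
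\end{equation}

\subsection*{Step 3: Kloosterman sums}

The derivatives of $W_1$ of order $j$ are $O(Q^{2+o(1)-j/d+O(j\theta)})$. Apply Poisson summation in $q$ modulo $c$. Only $Q^{O(\theta)}$ frequencies matter, so \eqref{eq:inner} is bounded, up to a negligible error, by
\[
Q^{2+O(\theta)}\max_{k\in\fd^{-1}}\Bigg|\sum_{\substack{a',y\bmod c,\ a'y\equiv m\ (c)\\a'\equiv a_0',\ y\equiv q_0\ (M)}}e\Big(\frac{\mu a'+ky}c\Big)\Bigg|.
\]
This complete sum factors over the prime powers $\fp^j\,\|\,c$.

A congruence $a'y\equiv m\pmod{\fp^j}$ has at most $(j+1)N\fp^j$ solutions, and this bounds every local factor. Suppose next that $\fp\,\|\,q'$ and $\fp\nmid M\mu$. Then $m\equiv-h\not\equiv0\pmod\fp$, and the character in $a'$ is nontrivial. The local factor is a Kloosterman or Ramanujan sum, which is at most $2\sqrt{N\fp}$ by Weil's bound. The part of $c$ at all other primes divides $M^2\mu\,\mathfrak q'_2$, where $\mathfrak q'_2$ is the powerful part of $q'\OO$. The complete sum is therefore
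\[
\ll Q^{1/2+O(\theta)}(N\mathfrak q_2')^{1/2}.
\]
By \eqref{eq:count},
\[
\sum_{q'\in\QQ}(N\mathfrak q_2')^{1/2}\ll Q\sum_{\substack{\fb\text{ powerful}\\N\fb\le Q}}N\fb^{-1/2}\ll Q^{1+o(1)}.
\]
Altogether,
\[
\Sigma\ll Q^{3+o(1)}+Q^{4-\theta+2d\theta^2+o(1)}+Q^{7/2+O(\theta)}.
\]
Taking $\theta$ small enough proves the proposition. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:count}

We may assume that $\ep\le1$. Let $\mathcal F$ be the set of $\chi\in\bigcup_{q\in\QQ}\XX(q)$ with $\|t(\chi)\|\le\ep$.

\subsection*{Step 1: An upper bound for the second moment}

We first note that, for arbitrary coefficients,
\begin{equation}\label{eq:LSH}
\sum_{\chi\in\mathcal F}\Big|\sum_{N\fm\le Z}c_\fm\chi(\fm)\Big|^2\ll(Q^2+Z)\sum_\fm|c_\fm|^2.
\end{equation}
To see this, split the sum into ideal classes and write $\fm\fc=\xi\OO$ with $\xi$ balanced. Then
\[
\chi(\fm)=\overline\chi(\fc)\,\psi(\xi)\exp\Big(-i\sum_vd_vt_v(\chi)\log\frac{|\xi_v|}{N\xi^{1/d}}\Big).
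\]
Both $t(\chi)$ and the logarithms are bounded, so the Taylor series of the exponential separates $\chi$ from $\xi$ at a bounded cost. By Lemma \ref{lem:orth}, each $\psi$ lies under $O(1)$ members of $\mathcal F$. Thus \eqref{eq:LSH} follows from the dual form of Lemma \ref{lem:LS}(ii).

Now use \eqref{eq:afe} with $X=Q^2$. By \eqref{eq:LSH} and \eqref{eq:RS}, the first sum has $\ell^2(\mathcal F)$-norm $O(Q\LL^{1/2})$. In the second sum, the argument of $V_t^*$ is $\gg N\fm/Q^2$. Insert \eqref{eq:Vstar} and apply Minkowski's inequality and \eqref{eq:LSH}. For the terms with $N\fm\le Q^2$ we integrate on $\Re s=1/\LL$, which gives $O(Q\LL^{1/2}\log\LL)$. For each block $N\fm\asymp2^jQ^2$, $j\geq0$, we integrate on $\Re s=2$, which gives $O(2^{-j}Q)$. Hence
\begin{equation}\label{eq:second}
\sum_{\chi\in\mathcal F}|L(\tfrac12,\pi\otimes\chi)|^2\ll Q^2\LL(\log\LL)^2.
\end{equation}

\subsection*{Step 2: Counting the nonzero values}

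Let $\mathcal N$ be the number of $\chi\in\mathcal F$ with $L(\frac12,\pi\otimes\chi)\neq0$, and fix an integer $j>2$. By \eqref{eq:w} and Lemma \ref{lem:orth}, the sum of $w(q)^j$ over the characters in $\mathcal F$ is $O(Q^2)$. Apply Proposition \ref{prop:moment} with $\fa=\OO$, followed by \eqref{eq:M}, H\"older's inequality and \eqref{eq:second}. This gives
\[
\frac{Q^2}{(\log\LL)^{2d+3}}\ll|I|\ll\big(Q^2\LL(\log\LL)^2\big)^{1/2}\,(Q^2)^{1/j}\,\mathcal N^{1/2-1/j}.
\]
Therefore
\[
\mathcal N\ge Q^2\LL^{-j/(j-2)-o(1)}.
\]
Every character in $\mathcal F$ has conductor prime to $\ff$ and of norm at most $Q$. Choosing $j$ with $2/(j-2)<\ep$ completes the proof. \qed

\end{document}
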